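\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{nonumtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Finding Large Linear Patterns of Complexity One in the Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nontrivial $s$-configuration consists of $s$ distinct integers together with their pairwise averages. We prove that the primes up to $N$ contain one with $s\gg\log N/\log\log N$. The Hardy--Littlewood heuristic predicts that this order of magnitude is best possible. Earlier work gives $s\geq(\log N)^{1/36-o(1)}$. The $s$ generating primes may be taken from any subset of positive relative density. As a corollary, we obtain a bound of Linnik type: the first $s$-configuration of primes occurs below $s^{O(s)}$.
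\end{abstract}

\maketitle

\section{Introduction}

Van der Corput showed that the primes contain infinitely many $3$-term arithmetic progressions. Balog \cite{balog} found the following extension.

\begin{nonumtheorem}[Balog]
For every $s\geq2$ there are $s$ distinct primes such that the average of any two of them is also prime.
\end{nonumtheorem}

In the language of Dousse \cite{dousse} and Shao \cite{shao}, the primes contain a nontrivial $s$-\emph{configuration}, that is, a set
\[
\{(p_i+p_j)/2:1\leq i\leq j\leq s\}
\]
with $p_1,\dots,p_s$ distinct. This system of linear forms has complexity one in the sense of Green and Tao \cite{gt}, so for fixed $s$ it is accessible to the circle method. Our question is how large $s$ can be inside $[N]=\{1,\dots,N\}$.

One approach uses only the density of the primes. Shao \cite{shao} found $s$-configurations in all subsets of $[N]$ of density $(\log N)^{-c(s)}$, which does not reach the primes. Building on Kelley and Meka \cite{km}, Beker \cite{beker} showed that density $\alpha$ suffices when $\log N\geq Cs^{68}\log^{16}(2/\alpha)$. Zhi \cite{zhi} lowered the exponent of $s$ to $36$. Taking $\alpha\asymp1/\log N$ gives the best previous bound that we know.

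\begin{theorem}[Consequence of \cite{zhi}]
The primes in $[N]$ contain a nontrivial $s$-configuration with $s\geq(\log N)^{1/36-o(1)}$.
\end{theorem}

Our main result is the following.

\begin{theorem}\label{main}
For every $0<\delta\leq1$ there is $c(\delta)>0$ such that the following holds for all sufficiently large $N$. Let $A\subset[N]$ be a set of at least $\delta N/\log N$ primes. Then there are $p_1,\dots,p_s\in A$, with
\[
s\geq c(\delta)\frac{\log N}{\log\log N},
\]
such that the numbers $(p_i+p_j)/2$, $1\leq i\leq j\leq s$, are distinct primes.
\end{theorem}

This should be sharp up to the constant. Put $t=s(s+1)/2$. The singular series of the system is at most $(C\log s)^t$, so the Hardy--Littlewood main term is at most $N^s(C\log s/\log N)^t$. For $s=\lceil(2+\epsilon)\log N/\log\log N\rceil$ this tends to zero. See Granville \cite{granville} for predictions of this kind. The upper bound is only a heuristic, and we do not prove it. Our argument also uses the arithmetic of the primes, and gives no new bound for arbitrary dense sets.

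For two different sets $B,B'$ with all sums $b+b'$ prime, the size $\log N/\log\log N$ follows from a counting argument of Pomerance, S\'ark\"ozy and Stewart \cite{pss}. That argument does not give $B=B'$. Theorem \ref{main} does, after a shift by $1$.

\begin{corollary}\label{cor}
There is an absolute constant $C$ such that for every $s\geq2$ there is a set $B$ of $s$ positive integers for which $B+B+1$ consists of $s(s+1)/2$ primes, all at most $s^{Cs}$.
\end{corollary}

To prove Theorem \ref{main} we choose the points one at a time, keeping a set of candidates for the next point. This set eventually has density $N^{-c}$. We must show that a proportion of about $\log\log N/\log N$ of its pairs still have prime average. This holds if the set is suitably spread among residue classes, and spreadness can be restored by passing to a progression. The difficulty is to keep the modulus below a small power of $N$. For this we maintain a sieve upper bound on the number of candidates in \emph{every} relevant residue class. Each step loses only a constant factor between that upper bound and our lower bound. The total density increment available is therefore $O(1)^s$, and the modulus stays below $(\log N)^{O(s)}$. This comparison is the main new point.

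Several ingredients are borrowed. Approximating the primes by Ramanujan sums goes back to Heath-Brown \cite{hb}, and Green \cite{green} uses character-twisted versions to obtain a power saving. The moment estimate of Section \ref{s3} is in the spirit of Montgomery and Vaughan \cite{mv2}. It is also an elementary relative of the level-$d$ inequalities of Keller, Lifshitz and Marcus \cite{klm} and of Green and Sawhney \cite{gs}. The Fourier expansion of Selberg's weight is used as in Ramar\'e \cite{ramare}. Obtaining a spread set by maximizing a weighted density is familiar from \cite{alwz,km}.

Section \ref{s2} collects what we need about primes. Section \ref{s3} proves the moment estimate and deduces the sieve bound. Section \ref{s4} counts prime sums in a spread set, and Section \ref{s5} runs the iteration. Corollary \ref{cor} is deduced in Section \ref{s6}.

\section{Primes and Ramanujan Sums: Basic Properties}\label{s2}

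Fix $\delta$ and $A$ as in Theorem \ref{main}. Let $\eta>0$ be a sufficiently small absolute multiple of $\delta$, and let $0<\kappa\leq10^{-6}$ be sufficiently small in terms of $\eta$. We take $N$ large in terms of these. Implied constants are absolute unless indicated, while $o(1)$ may depend on $\delta$. Put
\[
L=\log N,\qquad \rho=\frac{\log L}{L},\qquad P=L^{20}.
\]
A prime is \emph{small} if it is at most $L^{1/2}$, \emph{medium} if it lies in $(L^{1/2},P]$, and \emph{large} otherwise. By Mertens' theorem,
\begin{equation}\label{mertens}
\sum_{p\text{ medium}}\frac1p\ll1.
\end{equation}
We write $e(t)=e^{2\pi it}$ and $c_d(n)=\sum_{b\bmod d,\,(b,d)=1}e(bn/d)$. The Ramanujan sum $c_d(n)$ is multiplicative in $d$, satisfies $|c_d(n)|\leq\varphi(d)$, and has $c_p(n)=p1_{p\mid n}-1$.

We quote two theorems. The first is due to Gallagher \cite{gallagher}, in the form of \cite[Lemma 4.3]{mv}. For the second see \cite[Theorem 3.1]{vaughan}.

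\begin{lemma}[Gallagher]\label{gal}
There is an absolute $c>0$ such that the following holds for $\exp(\sqrt{\log X})\leq T\leq X^c$. Among the primitive characters of conductor at most $T$ there is at most one exceptional character $\chi_1$. It is real, and it comes with a number $\beta<1$ satisfying $1-\beta\ll1/\log T$. Put $w_\chi(n)=1$ for the trivial character, $w_{\chi_1}(n)=-n^{\beta-1}$, and $w_\chi=0$ otherwise. Then
\[
\sum_\chi\max_I\frac1{|I|+X/T}\Big|\sum_{p\in I}\chi(p)\log p-\sum_{n\in I}w_\chi(n)\Big|\ll\exp\Big(-c\frac{\log X}{\log T}\Big),
\]
where $\chi$ runs over these primitive characters and $I$ over intervals of integers in $[1,X]$.
\end{lemma}

\begin{lemma}[Vinogradov]\label{vin}
If $(b,g)=1$, $g\leq X$ and $|\alpha-b/g|\leq g^{-2}$, then
\[
\sum_{p\leq X}e(\alpha p)\log p\ll(Xg^{-1/2}+X^{4/5}+X^{1/2}g^{1/2})(\log X)^4.
\]
\end{lemma}

It is convenient to write primes as $2x+1$. The average of $2x+1$ and $2y+1$ is then $x+y+1$.

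\begin{lemma}[The initial progression]\label{setup}
There are a number $Q\in[N^\kappa,N^{20\kappa}]$, an integer $q_0\leq Q^{1/10}$ divisible by every small prime, and numbers $\tau_\chi\in[-1,1]$, indexed by the primitive characters of conductor at most $Q$, with the following properties.
\begin{enumerate}
\item At most two of the $\tau_\chi$ are nonzero. The corresponding characters are real, and their conductors divide $q_0$.
\item With $I$ running over intervals of at least $N/2Q^2$ integers in $(\delta N/4,2N]$,
\[
\sum_\chi\max_I\Big|\frac1{|I|}\sum_{p\in I}\chi(p)\log p-\tau_\chi\Big|\leq\eta.
\]
\item There is a residue $a_0$ such that
\[
S_0=\{x\equiv a_0\ (\mathrm{mod}\ q_0):2x+1\in A,\ 2x+1>\delta N/4\}
\]
has size at least $\delta N/(4q_0L)$, and $\sum_\chi\tau_\chi\chi(2a_0+1)\geq\delta/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{gal} with $X=2N$ and $T=N^{40\kappa}$. Let $W=N^{o(1)}$ be the product of the small primes. If $\chi_1$ exists and has conductor $f_1\leq N^\kappa$, take $Q=N^{20\kappa}$ and $q_0=\operatorname{lcm}(W,f_1)$. Otherwise take $Q=N^\kappa$ and $q_0=W$, so that no character of conductor at most $Q$ is exceptional.

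Put $\tau_\chi=1$ for the trivial character, $\tau_{\chi_1}=-N^{\beta-1}$ in the first case, and $\tau_\chi=0$ otherwise. Then (1) holds. On $(\delta N/4,2N]$ we have $n^{\beta-1}=N^{\beta-1}+o(1)$. Also $|I|+X/T\leq5|I|$. So (2) holds if $\kappa$ is small enough.

At least $\delta N/2L$ elements of $A$ exceed $\delta N/4$. They lie in the $2\varphi(q_0)$ reduced classes modulo $2q_0$. Choosing the most popular class $2a_0+1$ gives $|S_0|\geq\delta N/(4\varphi(q_0)L)$. By orthogonality and (2),
\[
\frac{\delta N}{8\varphi(q_0)}\leq\sum_{\substack{\delta N/4<p\leq N\\p\equiv2a_0+1\ (q_0)}}\log p\leq\frac N{\varphi(q_0)}\Big(\sum_\chi\tau_\chi\chi(2a_0+1)+\eta\Big).
\]
This proves (3).
\end{proof}

From now on $\chi$ denotes a primitive character of conductor $f=f_\chi\leq Q$. Note that $Q^{100}\leq N^{1/400}$.

Let $\vartheta(n)=\log n$ if $n$ is a prime in $(Q,2N]$, and $\vartheta(n)=0$ otherwise. With $H=\lfloor N/Q^2\rfloor$, define
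\[
\vartheta^\sharp(n)=\frac1H\sum_{h=1}^H\vartheta(n+h)\sum_{g\leq Q}c_g(h),\qquad
u_\chi(n)=\frac1H\sum_{h=1}^H\vartheta(n+h)\chi(n+h).
\]

\begin{lemma}[Approximating the primes]\label{approx}
For every $S\subset[N]$,
\begin{equation}\label{bilinear}
\Big|\sum_{x,y\in S}(\vartheta-\vartheta^\sharp)(x+y+1)\Big|\ll NQ^{-1/2}L^4|S|.
\end{equation}
Moreover,
\begin{equation}\label{expansion}
\vartheta^\sharp(n)=\sum_\chi u_\chi(n)\overline{\chi}(n)\frac f{\varphi(f)}\sum_{\substack{d\leq Q/f\\(d,f)=1}}\frac{\mu(d)c_d(n)}{\varphi(d)}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\hat F(\alpha)=\sum_nF(n)e(\alpha n)$. Then $\widehat{\vartheta^\sharp}=\hat\vartheta K$, where
\[
K(\alpha)=\sum_{b/g}\frac1H\sum_{h=1}^He(h(b/g-\alpha))
\]
and $b/g$ runs over the reduced fractions modulo $1$ with $g\leq Q$. There are at most $Q^2$ such fractions, and they are $Q^{-2}$-separated. Those other than the one nearest to $\alpha$ thus contribute $O(Q^4/H)=O(1/Q)$. In particular $|K|\leq2$.

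By Dirichlet's theorem, $|\alpha-b/g|\leq Q/(gN)$ for some reduced fraction with $g\leq N/Q$. If $g\leq Q$, then $K(\alpha)=1+O(1/Q)$ and $\hat\vartheta(\alpha)\ll N$. Otherwise Lemma \ref{vin} gives $\hat\vartheta(\alpha)\ll NQ^{-1/2}L^4$. Hence $\|\hat\vartheta-\widehat{\vartheta^\sharp}\|_\infty\ll NQ^{-1/2}L^4$, and Parseval's identity gives \eqref{bilinear}.

For $(m,g)=1$, orthogonality gives
\[
c_g(m-n)=\sum_{\xi\bmod g}\xi(m)\,k_\xi(n),\qquad k_\xi(n)=\frac1{\varphi(g)}\sum_{b\bmod g}\overline\xi(b)c_g(b-n).
\]
The coefficient $k_\xi(n)$ factors over the prime powers dividing $g$. For $g=p^j$ it equals
\[
\frac1{\varphi(p^j)}\Big(p^j\overline\xi(n)-p^{j-1}\sum_{b\equiv n\ (p^{j-1})}\overline\xi(b)\Big).
\]
This is $\overline\xi(n)p^j/\varphi(p^j)$ if $\xi$ is primitive, $-c_p(n)/(p-1)$ if $j=1$ and $\xi$ is principal, and zero otherwise. Taking $m=n+h$ and grouping the characters $\xi$ by the primitive character that induces them, we obtain \eqref{expansion}.
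\end{proof}

\section{A Moment Estimate for the Large Primes}\label{s3}

We now show that large primes have almost no effect on a set that is not too concentrated in their residue classes. It is essential that the exceptional set is small by a power of $N$.

\begin{proposition}[Large primes are negligible]\label{moment}
Let $\mathcal E$ be a set of squarefree integers in $[1,N^{1/100}]$ that contains $1$, is closed under taking divisors, and involves only large primes. Let $|\beta_\ell|\leq3^{\omega(\ell)}/\varphi(\ell)$. Let $F:\Z\to\C$ be finitely supported, with
\begin{equation}\label{hyp}
\sum_{y\equiv b\ (\ell)}|F(y)|\leq\ell^{-3/4}\qquad(\ell\in\mathcal E,\ b\in\Z).
\end{equation}
Let $I$ be an arithmetic progression of length at least $N^{1/2}$ whose common difference is coprime to every $\ell\in\mathcal E$. Then
\[
\Big|\sum_{\ell\in\mathcal E,\ \ell>1}\beta_\ell\sum_yF(y)c_\ell(x+y+1)\Big|\leq\frac1L
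\]
for all but at most $N^{-1/200}|I|$ elements $x\in I$.
\end{proposition}

\begin{proof}
By translating $I$ we may replace $x+y+1$ by $x+y$. Let $Y=2^iP\leq N^{1/100}$ with $i\geq0$, and let $g(x)$ be the part of the sum with $Y<\ell\leq2Y$. Let $r$ be the largest even integer with $(2Y)^r\leq N^{1/10}$. Then $2\leq r\leq L$ and $2^r=N^{o(1)}$, so $Y^r\geq N^{0.07}$. We claim that
\begin{equation}\label{claim}
\E_{x\in I}|g(x)|^r\leq3Y^{-r/4}.
\end{equation}
Given this, Markov's inequality shows that $|g(x)|\leq Y^{-1/8}$ outside a proportion $3Y^{-r/8}\leq3N^{-0.008}$ of $I$. There are at most $L$ values of $Y$, and the sum of the $Y^{-1/8}$ is $O(L^{-5/2})$. The proposition follows.

To prove \eqref{claim}, expand:
\[
\E_{x\in I}|g(x)|^r\leq\sum_{\ell_1,\dots,\ell_r}\ \sum_{y_1,\dots,y_r}\prod_i|\beta_{\ell_i}F(y_i)|\ \Big|\E_{x\in I}\prod_ic_{\ell_i}(x+y_i)\Big|.
\]
The last product has period $\operatorname{lcm}(\ell_1,\dots,\ell_r)\leq(2Y)^r$ and size at most $\prod_i\varphi(\ell_i)$. Replacing its average over $I$ by its average over a full period therefore costs at most
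\[
2(2Y)^rN^{-1/2}\Big(\sum_{\ell\in\mathcal E,\ \ell\leq2Y}3^{\omega(\ell)}\Big)^r\leq2(2Y)^{3r}N^{-1/2}\leq2N^{-1/5}\leq Y^{-r/4}
\]
in total.

Fix $\ell_1,\dots,\ell_r$. Put $J_p=\{i:p\mid\ell_i\}$ and $t_p=|J_p|$. The complete average is the product over $p$ of
\[
M_p=\E_{x\bmod p}\prod_{i\in J_p}c_p(x+y_i).
\]
It vanishes if some $t_p=1$. Suppose $t_p\geq2$, and let $t^*$ be the largest number of indices $i\in J_p$ whose $y_i$ lie in one class modulo $p$. Since $|c_p(n)|\leq1+p1_{p\mid n}$,
\[
|M_p|\leq1+\frac{t_p(1+p)^{t^*}}p\leq3t_p(1+p)^{t^*-1}\leq3t_p\prod_{\substack{i\in J_p\\i\neq\min J_p}}\Big(1+p\sum_{j<i}1_{y_i\equiv y_j\ (p)}\Big).
\]
Now sum over $y_r,y_{r-1},\dots,y_1$ in this order. Let $\mathcal P_i$ be the set of $p\mid\ell_i$ with $i\neq\min J_p$. Expanding the product and using \eqref{hyp}, we have, for any $y_1,\dots,y_{i-1}$,
\[
\sum_{y_i}|F(y_i)|\prod_{p\in\mathcal P_i}\Big(1+p\sum_{j<i}1_{y_i\equiv y_j\ (p)}\Big)\leq\prod_{p\in\mathcal P_i}(1+rp^{1/4}).
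\]
Thus the tuple $(\ell_1,\dots,\ell_r)$ contributes at most
\begin{align*}
\prod_{p:\,t_p\geq2}3t_p\Big(\frac4p\Big)^{t_p}(2rp^{1/4})^{t_p-1}
&\leq\prod_{p:\,t_p\geq2}(24r)^{t_p}p^{-3t_p/4-1/4}\\
&\leq Y^{-r/4}\prod_{p:\,t_p\geq2}(24r)^{t_p}p^{-t_p/2-1/4},
\end{align*}
where we used $\prod_pp^{t_p}=\prod_i\ell_i\geq Y^r$. The sets $J_p$ determine the tuple, and there are at most $r^t$ choices of $J_p$ with $|J_p|=t$. The sum over all tuples is therefore at most
\[
Y^{-r/4}\prod_{p>P}\Big(1+p^{-1/4}\sum_{t\geq2}(24r^2p^{-1/2})^t\Big)\leq Y^{-r/4}\exp\big(O(L^4P^{-1/4})\big)\leq2Y^{-r/4}.
\]
This proves \eqref{claim}.
\end{proof}

The first application is an upper bound sieve for translates of a sparse set.

\begin{corollary}[Sieve bound]\label{sieve}
There is an absolute constant $C_1\geq1$ with the following property. Let $k\leq N$ be a positive integer, let $V>0$, and let $Z\subset[N]$. Suppose that
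\[
|Z\cap(b+\ell\Z)|\leq V\ell^{-3/4}
\]
for all $b$ and all squarefree $\ell\leq N^{1/100}$ composed of large primes not dividing $k$, including $\ell=1$. Then for all but at most $N^{1-1/200}$ elements $x\in[N]$, the number of $y\in Z$ for which $x+y+1$ is a prime exceeding $N^{1/200}$ is at most $C_1\rho V$.
\end{corollary}

\begin{proof}
Let $\mathcal E$ be the set of $\ell$ in the hypothesis, and put $R=N^{1/200}$. Define
\[
G=\sum_{\ell\in\mathcal E,\ \ell\leq R}\frac1{\varphi(\ell)},\qquad
\nu(n)=\Big(\sum_{\ell\in\mathcal E,\ \ell\leq R}\frac{\mu(\ell)c_\ell(n)}{\varphi(\ell)}\Big)^2.
\]
Then $\nu\geq0$, and $\nu(n)=G^2$ for every prime $n>R$. With $k'=k\prod_{p\leq P}p$, we have
\[
\log R\leq\sum_{\ell\leq R}\frac{\mu^2(\ell)}{\varphi(\ell)}\leq\frac{k'}{\varphi(k')}G\ll G\log P,
\]
because $k$ has at most $L$ large prime factors. Hence $G\gg1/\rho$.

Expand the square using $c_p^2=(p-1)+(p-2)c_p$. A term involving $c_\ell$ comes from a pair $(ghj_1,ghj_2)$ with $\ell=hj_1j_2$ and $g\leq R$. Its coefficient has absolute value at most
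\[
\frac{\varphi(g)\varphi(h)}{\varphi(g)^2\varphi(h)^2\varphi(j_1)\varphi(j_2)}=\frac1{\varphi(g)\varphi(\ell)}.
\]
There are $3^{\omega(\ell)}$ factorizations $\ell=hj_1j_2$, and the terms with $\ell=1$ sum to exactly $G$. So $\nu=G\sum_{\ell\in\mathcal E}\beta_\ell c_\ell$ with $\beta_1=1$ and $|\beta_\ell|\leq3^{\omega(\ell)}/\varphi(\ell)$.

Apply Proposition \ref{moment} with $F=1_Z/V$ and $I=[N]$. Outside the exceptional set, the quantity to be bounded is at most
\[
G^{-2}\sum_{y\in Z}\nu(x+y+1)\leq G^{-1}(|Z|+V/L)\leq2V/G\ll\rho V.\qedhere
\]
\end{proof}

\section{Counting Prime Sums in a Spread Set}\label{s4}

Let $\psi$ be the multiplicative function on squarefree integers given by
\[
\psi(p)=1+\eta\quad(p\leq P),\qquad\psi(p)=p^{1/8}\quad(p>P).
\]

\begin{definition}[Spread sets]
Let $q$ be a multiple of $q_0$. A set $S\subset S_0$ is \emph{spread modulo $q$} if it lies in one residue class modulo $q$ and
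\[
|S\cap(b+m\Z)|\leq|S|\frac{\psi(m)^2}m
\]
for all $b$ and all squarefree $m\leq Q$ coprime to $q$.
\end{definition}

Such a set must be almost equidistributed modulo each medium prime not dividing $q$. Much less is required at the large primes.

\begin{proposition}[Many prime sums]\label{edges}
Let $S$ be spread modulo $q\leq Q^{1/2}$, with $|S|\geq NQ^{-1/3}$. Then $x+y+1$ is prime for at least $\delta\rho|S|^2/40$ pairs $(x,y)\in S^2$.
\end{proposition}

\begin{proof}
Write $n=x+y+1$, and let $\E$ denote the average over $x,y\in S$. Then $\delta N/4<n\leq N$. Also $n\equiv2x+1\pmod q$, so $(n,q)=1$. Put $\Gamma=q/\varphi(q)$. Since every small prime divides $q$, we have $\Gamma\geq\frac12\log L$. As $\vartheta(n)\leq L$, it suffices to show that $\E\vartheta(n)\geq\delta\Gamma/20$. By \eqref{bilinear},
\[
\E\vartheta(n)=\E\vartheta^\sharp(n)+o(1).
\]

In \eqref{expansion}, factor each squarefree $d$ as $d_0v\ell$. Here $d_0\mid q$, while $v$ and $\ell$ are products of medium and large primes, respectively, not dividing $q$. Since $c_{d_0}(n)=\mu(d_0)$, we obtain
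\begin{equation}\label{split}
\vartheta^\sharp(n)=\sum_\chi\sum_{v,\ell}\gamma_f\Big(\frac Q{fv\ell}\Big)u_\chi(n)\overline\chi(n)\frac{\mu(v)c_v(n)}{\varphi(v)}\frac{\mu(\ell)c_\ell(n)}{\varphi(\ell)}.
\end{equation}
The inner sum is restricted to $(v\ell,fq)=1$ and $fv\ell\leq Q$, and
\[
\gamma_f(Y)=\frac f{\varphi(f)}\sum_{\substack{d_0\mid q,\ d_0\leq Y\\(d_0,f)=1}}\frac{\mu^2(d_0)}{\varphi(d_0)}.
\]
By \eqref{mertens}, and since $f$ has at most $L$ large prime factors,
\[
0\leq\gamma_f(Y)\leq\prod_{p\mid fq}\frac p{p-1}\ll\Gamma.
\]
If $f\mid q$, then $\gamma_f(Q/f)=\Gamma$, because $Q/f\geq q$.

Let $U_\chi$ be the maximum of $|u_\chi|$ on $(\delta N/4,N]$. Lemma \ref{setup} gives $\sum_\chi U_\chi\leq3$. Put $\lambda=(1+\eta)^2\leq2$. We have $|c_v(n)|\leq\sum_{g\mid v}g1_{g\mid n}$. So for any fixed $x$ and $b$, and any $v,\ell$ as above, spreadness gives
\begin{equation}\label{weighted}
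\E_{y\in S}|c_v(x+y+1)|1_{y\equiv b\ (\ell)}\leq\sum_{g\mid v}\lambda^{\omega(g)}\ell^{-3/4}\leq3^{\omega(v)}\ell^{-3/4}.
\end{equation}
By \eqref{mertens}, we also have
\begin{equation}\label{euler}
\sum_v\frac{4^{\omega(v)}}{\varphi(v)}\ll1.
\end{equation}

\emph{The terms with $\ell>1$.} Fix $v$ and $\chi$ with $U_\chi>0$. Partition $[N]$ into progressions $I$ of common difference $fv$ and length between $N^{1/2}$ and $3N^{1/2}$. Each has diameter at most $N^{3/5}$. In each $I$ that meets $S$, choose $x_0\in I\cap S$, and write $n_0=x_0+y+1$. For $x\in I\cap S$,
\[
\overline\chi(n)c_v(n)=\overline\chi(n_0)c_v(n_0),\qquad|u_\chi(n)-u_\chi(n_0)|\ll N^{3/5}L/H\leq N^{-1/3}.
\]
Replacing $u_\chi(n)$ by $u_\chi(n_0)$ therefore changes the average of \eqref{split} by $O(Q^4N^{-1/3})=o(1)$ in total.

By \eqref{weighted}, the function
\[
F(y)=\frac{1_S(y)u_\chi(n_0)\overline\chi(n_0)c_v(n_0)}{|S|\,U_\chi3^{\omega(v)}}
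\]
satisfies \eqref{hyp}, with $\mathcal E$ the set of $\ell$ that occur for this $\chi$ and $v$. Apply Proposition \ref{moment} on each $I$. For all but $N^{1-1/200}$ elements $x\in S$, the terms with this $\chi,v$ and $\ell>1$ have average over $y$ of size
\[
O\Big(\frac{\Gamma U_\chi3^{\omega(v)}}{L\varphi(v)}\Big).
\]
The exceptional $x$ form a proportion at most $Q^{1/3}N^{-1/200}$ of $S$, and for them we use the trivial bound $O(Q^2)$. Sum over the at most $Q^3$ pairs $(\chi,v)$ and use \eqref{euler}. The terms with $\ell>1$ contribute $O(\Gamma/L+Q^6N^{-1/200})+o(1)=o(\Gamma)$.

\emph{The terms with $\ell=1$.} By Lemma \ref{setup}(2), \eqref{weighted} and \eqref{euler}, replacing $u_\chi(n)$ by $\tau_\chi$ in these terms costs $O(\eta\Gamma)$. At most two characters then remain. For each of them $f\mid q_0$, so $\overline\chi(n)=\chi(2a_0+1)$ is constant. The terms with $v=1$ contribute
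\[
\Gamma\sum_\chi\tau_\chi\chi(2a_0+1)\geq\delta\Gamma/10.
\]
For $v>1$, Parseval's identity modulo $v$ and spreadness give
\begin{align*}
|\E c_v(n)|&\leq\sum_{t=1}^{v-1}\big|\E_{y\in S}e(ty/v)\big|^2
=v\sum_{b\bmod v}\frac{|S\cap(b+v\Z)|^2}{|S|^2}-1\\
&\leq\lambda^{\omega(v)}-1\ll\eta4^{\omega(v)}.
\end{align*}
By \eqref{euler}, these terms contribute $O(\eta\Gamma)$.

Altogether $\E\vartheta(n)\geq(\delta/10-O(\eta)-o(1))\Gamma\geq\delta\Gamma/20$, by the choice of $\eta$.
\end{proof}

\section{Obtaining the Configuration by Iteration}\label{s5}

Put $D=Q^4$. Let $\mathcal M$ be the set of squarefree $m$ coprime to $q_0$ whose medium prime factors have product at most $D$ and whose large prime factors have product at most $N^{1/2}$. We call the latter product the \emph{large part} of $m$.

\begin{definition}[Bounded sets]
Let $m\in\mathcal M$ and $U>0$. A set $S\subset S_0$ is \emph{$(m,U)$-bounded} if it lies in one residue class modulo $m$ and
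\[
|S\cap(b+m'\Z)|\leq U\frac{\psi(m')}{m'}
\]
for all $b$ and all multiples $m'\in\mathcal M$ of $m$. We define its \emph{score} to be $\sigma(S,m)=|S|m/\psi(m)^2$.
\end{definition}

Boundedness involves $\psi$, whereas the score and spreadness involve $\psi^2$. This gap is what controls the modulus.

\begin{lemma}[Finding a spread subset]\label{respread}
Let $S$ be nonempty and $(m,U)$-bounded. There are a multiple $m^*\in\mathcal M$ of $m$ and an $(m^*,U)$-bounded set $S^*\subset S$ with
\[
\sigma(S^*,m^*)\geq\sigma(S,m),\qquad\psi(m^*)\leq\frac U{\sigma(S,m)}.
\]
If $m^*\leq Q$, then $S^*$ is spread modulo $q_0m^*$.
\end{lemma}

\begin{proof}
Among all sets $S^*=S\cap(b+m^*\Z)$ with $m\mid m^*\in\mathcal M$, choose one that maximizes $\sigma(S^*,m^*)$. It is $(m^*,U)$-bounded, and
\[
\sigma(S,m)\leq\sigma(S^*,m^*)\leq U/\psi(m^*).
\]
Suppose $m^*\leq Q$. If $m'\leq Q$ is squarefree and coprime to $q_0m^*$, then $m^*m'\in\mathcal M$. Maximality now gives $|S^*\cap(b+m'\Z)|\leq|S^*|\psi(m')^2/m'$ for every $b$.
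\end{proof}

\begin{proposition}[Iterative step for Theorem \ref{main}]\label{step}
Let $S$ be $(m,U)$-bounded and spread modulo $q_0m\leq Q^{1/2}$, with $|S|\geq NQ^{-1/3}$. Then there is $x\in S$ such that
\[
S'=\{y\in S:x+y+1\text{ is prime}\}
\]
has size at least $\delta\rho|S|/80$ and is $(m,C_1\rho U)$-bounded.
\end{proposition}

\begin{proof}
By Proposition \ref{edges}, at least $\delta\rho|S|/80$ elements $x\in S$ give $|S'|\geq\delta\rho|S|/80$. It remains to find one of them for which
\begin{equation}\label{target}
|S'\cap(b+m'\Z)|\leq C_1\rho U\psi(m')/m'
\end{equation}
for all $b$ and all multiples $m'\in\mathcal M$ of $m$.

Boundedness with $m'=m$ gives $U\geq|S|\geq NQ^{-1/3}$. If the large part of $m'$ exceeds $D$, then $\psi(m')\geq Q^{1/2}$. The right side of \eqref{target} is then at least $2N/m'$, and \eqref{target} holds for every $x$ because $m'\leq N$.

The remaining moduli satisfy $m'\leq D^2$, so at most $D^4$ residue classes are left. For each of them put
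\[
Z=S\cap(b+m'\Z),\qquad V=U\psi(m')/m',\qquad k=q_0m'.
\]
Let $\ell\leq N^{1/100}$ be squarefree and composed of large primes not dividing $k$. Then $m'\ell\in\mathcal M$, so $Z$ has at most $V\ell^{-7/8}$ elements in any class modulo $\ell$. All the sums $x+y+1$ with $x,y\in S$ exceed $\delta N/4$. Corollary \ref{sieve} therefore gives \eqref{target} for all but $N^{1-1/200}$ elements $x\in S$. The total number of excluded $x$ is at most
\[
Q^{16}N^{1-1/200}<\delta\rho|S|/80,
\]
so a suitable $x$ exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s=\lceil cL/\log L\rceil$, with $c>0$ small in terms of $\delta$ and $\kappa$. Put
\[
U_j=(C_1\rho)^j\frac{2N}{q_0},\qquad\sigma_j=\Big(\frac{\delta\rho}{100}\Big)^j\frac{\delta N}{4q_0L}.
\]
For $0\leq j\leq s$ we construct $x_1,\dots,x_j\in S_0$, a modulus $m_j\in\mathcal M$ and a set $T_j\subset S_0$ such that:
\begin{enumerate}
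\item the numbers $x_i+x_{i'}+1$, $1\leq i\leq i'\leq j$, are distinct primes;
\item property (1) persists when any $y\in T_j$ is appended as $x_{j+1}$;
\item $T_j$ is $(m_j,U_j)$-bounded, and $\sigma(T_j,m_j)\geq\sigma_j$.
\end{enumerate}
Take $T_0=S_0$ and $m_0=1$. Property (2) holds because $2y+1$ is prime for $y\in S_0$. Property (3) follows from Lemma \ref{setup}(3) and the fact that a class modulo $q_0m'\leq N$ has at most $2N/(q_0m')$ elements in $[N]$.

Suppose that stage $j<s$ has been reached. Apply Lemma \ref{respread} to $T_j$, obtaining $S^*$ and $m^*$. Then
\[
\psi(m^*)\leq\frac{U_j}{\sigma_j}=\Big(\frac{100C_1}\delta\Big)^j\frac{8L}\delta.
\]
The factors $\rho^j$ have cancelled. Every prime satisfies $\log p\leq\frac{\log P}{\log(1+\eta)}\log\psi(p)$, and so
\[
\log m^*\ll_\delta(j+\log L)\log L.
\]
If $c$ is small enough, this gives $m^*\leq Q^{1/10}$, and we also have $L^j\leq Q^{1/10}$. Thus $S^*$ is spread modulo $q_0m^*\leq Q^{1/5}$. Since $\delta\rho/100\geq1/L$,
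\[
|S^*|\geq\frac{\sigma_j}{m^*}\geq\frac{\delta N}{4L^{j+1}q_0m^*}\geq NQ^{-1/3}.
\]

Proposition \ref{step} now gives $x_{j+1}\in S^*$ and a set $S'\subset S^*$. Property (1) holds at stage $j+1$, by (2) at stage $j$. Delete from $S'$ every $y$ for which $2y$ or some $y+x_i$ equals a sum $x_{i'}+x_{i''}$, where all indices are at most $j+1$. This removes at most $2s^3$ elements. Call the remaining set $T_{j+1}$, and put $m_{j+1}=m^*$.

Property (2) holds by construction. The set $T_{j+1}$ is $(m_{j+1},U_{j+1})$-bounded, and
\[
|T_{j+1}|\geq\frac{\delta\rho}{80}|S^*|-2s^3\geq\frac{\delta\rho}{100}|S^*|,
\]
which gives (3). This completes the induction.

Finally, take $p_i=2x_i+1\in A$ for $1\leq i\leq s$. Then $(p_i+p_{i'})/2=x_i+x_{i'}+1$, and (1) proves the theorem.
\end{proof}

\section{Proof of Corollary \ref{cor}}\label{s6}

Let $C$ be a large integer and put $N=s^{Cs}$. For every $s\geq2$,
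\[
\frac{\log N}{\log\log N}\geq\frac{Cs\log s}{\log C+2\log s}\geq\frac{Cs}{2\log C+2}.
\]
Apply Theorem \ref{main} with $\delta=1/2$ to the set of odd primes in $[N]$. If $C$ is large enough, we obtain odd primes $p_1,\dots,p_s\leq N$ for which the numbers $(p_i+p_j)/2$, $i\leq j$, are distinct primes. The set $B=\{(p_i-1)/2:1\leq i\leq s\}$ has the required properties. \qed

\end{document}
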